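# Homoclinics and positive entropy for $C^\infty$-generic geodesic flows in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be a closed manifold of dimension at least two that is not an aspherical manifold with fundamental group of intermediate growth. We prove that the geodesic flow has positive topological entropy for a $C^\infty$-open and dense set of Riemannian metrics on $M$. On spheres, on tori, and on every manifold that is neither simply connected nor aspherical, a $C^\infty$-open and dense set of metrics has a horseshoe. In particular, a $C^\infty$-generic metric on any non-aspherical closed manifold has infinitely many closed geodesics.

## 1. Introduction

Throughout, $M$ is a closed connected manifold of dimension at least two, and $\mathcal G$ is the space of smooth Riemannian metrics on $M$ with the $C^\infty$ topology. Let $\mathcal H\subset\mathcal G$ be the set of metrics that have a hyperbolic closed geodesic with a transverse homoclinic orbit. This set is open, even in the $C^2$ topology. By the Birkhoff–Smale theorem [KH], every metric in $\mathcal H$ has a horseshoe, positive topological entropy, and exponential growth of the number of prime closed geodesics. The question is whether $\mathcal H$ is dense.

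### Previous results

- Contreras [C] proved that $\mathcal H$ is **$C^2$-dense**, provided that a $C^2$-generic metric on $M$ has infinitely many closed geodesics (see the footnote in [CM]). His treatment of non-hyperbolic closed geodesics works in the $C^\infty$ topology. When all closed geodesics are hyperbolic he uses a Franks lemma, which is specific to $C^2$.
- In the $C^\infty$ topology there are results for surfaces, beginning with Knieper–Weiss [KW]; see also [XZ], and [CDHR] for three-dimensional Reeb flows. They rest on two-dimensional surfaces of section.
- In any dimension, Contreras and Mazzucchelli [CM] proved that a metric is a $C^\infty$-limit of metrics in $\mathcal H$ if it has a closed geodesic that is minimal in the sense of Aubry–Mather theory. This requires $b_1(M)\ne0$.
- Generic existence of infinitely many closed geodesics is known for finite fundamental group [R], for $b_1\neq0$ [CM], and under a condition on the action of $\pi_1$ on the higher homotopy groups [SZ]. Shelukhin and Zhang [SZ] raise the problem of extending it to all non-aspherical manifolds. The recent preprints [O, CDZ] treat all metrics on spheres and on simply connected compact rank-one symmetric spaces. We do not use them.

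To my knowledge, $C^\infty$-density of positive entropy was open even on $S^3$. The missing case is that of metrics whose closed geodesics are all hyperbolic; compare [Cl].

### New results

**Theorem A.** *Suppose that $M$ is not an aspherical manifold whose fundamental group has intermediate growth. Then the metrics with positive topological entropy contain a $C^\infty$-open and dense subset of $\mathcal G$.*

I know of no manifold that this hypothesis excludes.

A simply connected $M$ is *rationally elliptic* if $\pi_*(M)\otimes\mathbb Q$ is finite-dimensional. Examples are spheres and all simply connected compact homogeneous spaces.

**Theorem B.** *The set $\mathcal H$ is $C^\infty$-open and dense in each of the following cases:*

1. *$M$ is simply connected and rationally elliptic;*
2. *$M$ is neither simply connected nor aspherical;*
3. *some non-trivial element of $\pi_1(M)$ has a centralizer that is not infinite cyclic.*

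**Corollary C.** *On every non-aspherical $M$, a $C^\infty$-generic metric has infinitely many geometrically distinct closed geodesics.*

These results come from two connecting theorems. Call a prime hyperbolic closed geodesic $\gamma$ of $g$ **connectable** if there are arbitrarily $C^\infty$-small functions $u$, with vanishing 2-jet along $\gamma$, such that $\gamma$ has a transverse homoclinic for $e^ug$.

**Theorem D.** *Let $M$ be simply connected and rationally elliptic. There is a $C^0$-continuous function $L_*:\mathcal G\to(0,\infty)$ such that every prime hyperbolic closed geodesic of $g$ of length greater than $L_*(g)$ is connectable. For a $C^\infty$-generic metric, all but finitely many prime hyperbolic closed geodesics have transverse homoclinics.*

**Theorem E.** *Let $\gamma$ be a prime hyperbolic closed geodesic of Morse index zero on any $(M,g)$. Then $\gamma$ is connectable, unless all of the following hold:*

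1. *the lifts of $\gamma$ to the universal cover are globally minimizing;*
2. *for every $k\geq1$, the centralizer of $[\gamma]^k$ in $\pi_1(M)$ is the infinite cyclic group $\langle[\gamma]\rangle$;*
3. *$M$ is aspherical.*

We do not prove that $\mathcal H$ is dense on every manifold. Theorem B leaves out simply connected manifolds that are not rationally elliptic, and aspherical manifolds with cyclic centralizers.

### Method and credit

We compare $g$ with a metric $(1+V)g$, where $V\ge0$ vanishes exactly on $\gamma$. Suppose that no metric between the two has a homoclinic cycle at $\gamma$. Then a long closed geodesic on which the two energies differ by a bounded amount must be an iterate of $\gamma$. Hence, in a window around a high iterate of $\gamma$, both energies can be lowered simultaneously. On the other hand, inserting a fixed sphere of loops costs a bounded amount of both energies, and produces more topology than the iterates of $\gamma$ can carry.

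The conformal factor vanishing on $\gamma$, and the extraction of homoclinics from long closed geodesics, come from [CM]. Homotopies of bounded cost come from Bangert [B] and Bangert–Hingston [BH]. The use of a monotone family of functionals is in the spirit of Struwe [S] and Irie [I]. The use of one hyperbolic orbit in a bounded action window is in the spirit of Ginzburg–Gürel [GG].

## 2. Quoted results

Besides standard Morse theory of closed geodesics [K] and hyperbolic dynamics [KH], we use the following.

**(Q1)** (Bumpy metric theorem [A].) For each $T$, the metrics whose closed geodesics of length at most $T$ are all non-degenerate form an open dense set $\mathcal B_T\subset\mathcal G$. Such a metric has finitely many closed geodesics of length at most $T$. Every closed geodesic of length at most $T$ of a nearby metric is the continuation of one of them.

**(Q2)** (Contreras [C, Theorem C], with the genericity theorems of [KT, CP].) There is a residual subset of $\mathcal G$ in which every metric with a non-hyperbolic closed geodesic belongs to $\mathcal H$.

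**(Q3)** (Rademacher [R].) If $M$ is simply connected, the metrics with infinitely many prime closed geodesics contain a residual subset of $\mathcal G$.

**(Q4)** (Dinaburg; Gromov, Yomdin and Paternain; see [P, Chapter 5].) Every smooth metric on $M$ has positive topological entropy if $\pi_1(M)$ has exponential growth, or if $M$ is simply connected and not rationally elliptic.

**(Q5)** (Bott [Bo].) All iterates of a hyperbolic closed geodesic $\gamma$ are non-degenerate, and $\operatorname{ind}(\gamma^k)=k\operatorname{ind}(\gamma)$.

**(Q6)** (Cartan–Serre, Milnor–Moore [MM].) If $M$ is simply connected, the Hurewicz map $\pi_*(\Omega M)\otimes\mathbb Q\to H_*(\Omega M;\mathbb Q)$ is injective.

**(Q7)** (Gromov [G].) A finitely generated group of polynomial growth is virtually nilpotent.

## 3. Lowering two energies at once

Fix $g$ and a unit-speed hyperbolic closed geodesic $\gamma:\mathbb R\to M$ of minimal period $L$. It need not be simple. Put $\gamma^\pm(t)=\gamma(\pm t)$. These curves define two disjoint periodic orbits $\Gamma^\pm\subset TM$. A *shift* of a curve $c$ is a curve $c(\theta+\cdot)$.

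Choose a smooth function $V:M\to[0,1]$ whose zero set is the image of $\gamma$ and whose 2-jet vanishes there. Put
$$g_s=(1+sV)g,\qquad 0\le s\le1 .$$
Then $\gamma$ is a unit-speed closed geodesic of every $g_s$, with the same Jacobi equation. In particular it is hyperbolic for every $g_s$.

A *connection* is a unit-speed geodesic, other than a shift of $\gamma^\pm$, whose velocity tends to one of $\Gamma^\pm$ as $t\to-\infty$ and to one of $\Gamma^\pm$ as $t\to+\infty$. A *cycle* is either a connection from $\Gamma^+$ to itself, or a pair of connections, one from $\Gamma^+$ to $\Gamma^-$ and one from $\Gamma^-$ to $\Gamma^+$. Reversing a connection from $\Gamma^-$ to itself gives one from $\Gamma^+$ to itself. So any closed chain of connections yields a cycle.

The first lemma is a version of a result of Donnay and Petroll (see [BW]).

**Lemma 1.** *If $g_s$ has a cycle, then $\gamma$ is connectable for $g_s$.*

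*Proof.* Let $c$ be a connection of the cycle, and let $c'$ be the other one, if there is one. A compact set disjoint from $\gamma$ is visited by $c$ and $c'$ only during a bounded time interval. Two compact geodesic arcs either overlap or meet in finitely many points.

The geodesic $c$ does not overlap itself, because it is not periodic and no geodesic is a shift of its own reverse. It does not overlap $c'$, because $c$ and its reverse start at the same one of $\Gamma^\pm$, while $c'$ starts at the other. Hence some small ball centred on $c$ meets $\gamma\cup c\cup c'$ only in one short arc of $c$, traversed once.

In Fermi coordinates $(t,x)$ along this arc, let $u=\chi|x|^2$, where $\chi\ge0$ is supported in the ball and positive at its centre. For the metric $e^{2ru}g_s$, the curves $\gamma,c,c'$ remain unit-speed geodesics. In a parallel frame, the normal Jacobi equation along $c$ becomes
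$$J''+R(t)J=2r\,\chi(c(t))\,J .$$
The connection is transverse exactly when this equation has no non-zero solution that decays at both ends.

Suppose that such solutions $J_j$ exist for a sequence $0\ne r_j\to0$. Normalize their initial data and pass to a limit $J\ne0$, which solves the equation with $r=0$. The equations agree outside a compact interval, so $J$ also decays at both ends. Integration by parts gives $2r_j\int\chi\langle J_j,J\rangle=0$. Hence $\int\chi|J|^2=0$, which is impossible.

So $c$ is transverse for all small $r\neq0$. Treat $c'$ in the same way in a disjoint ball. By the inclination lemma, a transverse cycle yields a transverse homoclinic. ∎

If $\gamma$ is not connectable, we may therefore multiply $V$ by a small positive constant and assume:

> **(N)** None of the metrics $g_s$, $0\le s\le1$, has a cycle.

Assume (N) for the rest of this section. For an integer $m$ with $mL\geq2$, let
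$$\Lambda_m=H^1(\mathbb R/mL\mathbb Z,M).$$
Give it the complete Riemannian metric $\|\zeta\|^2=\int(|\zeta|^2+|\nabla_t\zeta|^2)\,dt$ defined by $g$. Then $\sup|\zeta|\le2\|\zeta\|$, independently of $m$. Put
$$E_s(c)=\frac12\int_0^{mL}|\dot c|_{g_s}^2\,dt=E_0(c)+sW(c),\qquad W(c)=\frac12\int_0^{mL}V(c)|\dot c|_g^2\,dt\ge0 .$$
Write $e_m=mL/2$. For $k\geq1$, the circles
$$O_k^\pm=\{t\mapsto\gamma^\pm(\theta+kt/m):\theta\in\mathbb R\}\subset\Lambda_m$$
are non-degenerate critical manifolds of every $E_s$. They have index $k\operatorname{ind}(\gamma)$ and energy $k^2L/(2m)$.

For a curve $c$, define
$$\rho^\pm(c,t)=\min_\theta\max_{|r|\le1}\operatorname{dist}\big(c(t+r),\gamma^\pm(\theta+r)\big),\qquad \rho=\min(\rho^+,\rho^-).$$
There is $\epsilon_0>0$ such that $\rho^+(c,t)$ and $\rho^-(c,t)$ are never both at most $\epsilon_0$.

**Lemma 2.** *Let $m_j\to\infty$, $s_j\in[0,1]$ and $c_j\in\Lambda_{m_j}$ satisfy*
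$$\sup_j\Big(W(c_j)+\int_0^{m_jL}(|\dot c_j|_{g_{s_j}}-1)^2dt\Big)<\infty,\qquad \|dE_{s_j}(c_j)\|\to0 .$$
*Then, along a subsequence and for one of the two signs, $\sup_t\rho^\pm(c_j,t)\to0$.*

*Proof.* We may assume that $s_j\to s$.

*Step 1: local limits.* Take any times $t_j$. The curves $x_j=c_j(t_j+\cdot)$ have bounded energy on each bounded interval. So a subsequence converges to a curve $c:\mathbb R\to M$, locally uniformly and weakly in $H^1_{\rm loc}$.

The usual Palais–Smale argument now applies. In a chart, test $dE_{s_j}$ on $\chi\cdot(x_j-c)$, where $\chi\geq0$ is a cutoff in time. These fields are bounded in norm and tend to zero uniformly. Together with weak convergence, this gives $\int\chi|\dot x_j-\dot c|^2\to0$. So the convergence is strong, and $c$ solves the geodesic equation of $g_s$.

The assumed bounds pass to the limit. Since $c$ has constant speed, that speed is $1$, and $\int_{\mathbb R}V(c)\,dt<\infty$. As $V\circ c$ is uniformly continuous, it tends to zero at both ends. The $\alpha$- and $\omega$-limit sets of $\dot c$ are connected, and consist of geodesics lying in the image of $\gamma$. Each of them is therefore $\Gamma^+$ or $\Gamma^-$. Thus $c$ is a shift of $\gamma^\pm$ or a connection of $g_s$.

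*Step 2: the limits form a closed chain.* Suppose that for some $\epsilon\in(0,\epsilon_0)$ the sets
$$B_j=\{t\in\mathbb R/m_jL\mathbb Z:\rho(c_j,t)\ge\epsilon\}$$
are non-empty along a subsequence. There is $w>0$ such that, for large $j$ and every $t\in B_j$, the interval $[t-1,t+1]$ contributes at least $w$ to $W(c_j)$. Otherwise Step 1 would give a limit geodesic $c$ with $V\circ c=0$ on $[-1,1]$ and $\rho(c,0)\geq\epsilon$, which is impossible.

Hence $B_j$ is covered by a bounded number of intervals of length $4$. Pass to a subsequence and merge those intervals that stay at bounded distance from one another. We obtain $N\geq1$, $R>0$, and cyclically ordered points $t_j^1,\dots,t_j^N\in B_j$ such that:

- $B_j$ lies in the $R$-neighbourhood of these points;
- the $N$ arcs complementary to this neighbourhood have lengths tending to infinity;
- each $c_j(t_j^i+\cdot)$ converges to a connection $c^i$ of $g_s$.

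By connectedness, on each complementary arc one of the inequalities $\rho^\pm<\epsilon$ holds throughout. We may assume that its sign does not depend on $j$. Then $c^i$ ends at the orbit where $c^{i+1}$ begins, with indices taken modulo $N$. This contradicts (N).

So $\sup_t\rho(c_j,t)\to0$. By connectedness, for large $j$ the sign realizing $\rho$ does not depend on $t$. ∎

**Lemma 3.** *Fix $A>0$. For all large $m$, if $c\in\Lambda_m$ is critical for some $E_s$, $s\in[0,1]$, and*
$$E_0(c)\ge e_m-A,\qquad E_1(c)\le e_m+A,$$
*then $c\in O_k^\pm$ for some $k$. If $L>2A$, then $k=m$.*

*Proof.* Such a loop has $W(c)\le2A$. Its constant $g_s$-speed $v$ satisfies $|v^2-1|\le2A/(mL)$. So Lemma 2 applies to any sequence of such loops with $m\to\infty$. Along a subsequence, their unit tangent vectors converge uniformly to $\Gamma^+$ or to $\Gamma^-$.

These two orbits are hyperbolic for the whole compact family $g_s$. Hence they have a neighbourhood, independent of $s$, that contains no other unit-speed periodic orbit. This proves the first claim.

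If $k\ne m$, then $|k^2L/(2m)-e_m|\ge L/2$. This proves the second claim. ∎

**Lemma 4.** *Fix $m$ and $a<b$. Let $O$ be the set of points of*
$$\Delta=\{E_0\ge a\}\cap\{E_1\le b\}$$
*that are critical for some $E_s$, $s\in[0,1]$. Suppose that $O$ is a finite, possibly empty, union of circles $O_k^\pm$, each of which either lies in $\{E_0=a\}$ or consists of local minima of $E_0$.*

*Then, for every neighbourhood $U$ of $O$, there are a flow $\psi_t$ on $\Lambda_m$ and a time $T>0$ such that $\psi_t$ fixes $O$ pointwise, both $E_0$ and $E_1$ are non-increasing along the flow, and*
$$\psi_T(\{E_1\le b\})\subset\{E_0<a\}\cup U .$$

*Proof.* Let $\lambda(c)=\min_{s\in[0,1]}\|dE_s(c)\|$. This function is locally Lipschitz. The gradients $\nabla E_s(c)$ form a segment. Its point $v$ of least norm satisfies
$$\langle v,\nabla E_i(c)\rangle\ge\|v\|^2=\lambda(c)^2,\qquad i=0,1.$$
A partition of unity therefore gives a smooth vector field $Z$ on $\{\lambda>0\}$ with
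$$\|Z\|\le1,\qquad dE_i(Z)\le-\lambda/2\quad(i=0,1).$$

Let $U_r$ be the open $r$-neighbourhood of $O$. By the Palais–Smale condition for the compact family $E_s$,
$$\delta(r):=\min\{1,\inf\nolimits_{\Delta\setminus U_r}\lambda\}>0\qquad\text{for every }r>0 .$$
Choose $r$ so that the $3r$-neighbourhoods of the circles are disjoint and contained in $U$. Require also that each circle of local minima minimizes $E_0$ on its $3r$-neighbourhood. Then choose $r'<r$ so that, on the $r'$-neighbourhood of each circle, $E_0$ exceeds its value on that circle by less than $r\delta(r)/2$.

Multiply $Z$ by a cutoff function of $\lambda$ that vanishes near $0$ and equals $1$ on $[\delta(r'),\infty)$. The result is a bounded, locally Lipschitz vector field on $\Lambda_m$. Let $\psi_t$ be its flow, and take $T>2(b-a)/\delta(r')$.

Consider a trajectory that starts in $\{E_1\le b\}$ and is not in $\{E_0<a\}$ at time $T$. It stays in $\Delta$ during $[0,T]$. Since $a\le E_0\le b$ on $\Delta$, it must meet $U_{r'}$.

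Suppose that it later reaches $\partial U_{2r}$. It has then spent time at least $r$ outside $U_r$, so its value of $E_0$ is strictly below the value on the nearby circle. This is impossible both for a circle at level $a$ and for a circle of local minima. So the trajectory lies in $U$ at time $T$. ∎

## 4. Proof of Theorem D

### A sphere of loops at every point

The next lemma is a standard fact about Gottlieb groups; compare [La].

**Lemma 5.** *Let $M$ be simply connected and rationally elliptic, and let $x_0\in M$. There are $d\ge1$, a point $z_0\in S^d$, and a smooth map $\beta:S^d\times M\times[0,1]\to M$ such that:*

- *$\beta(z,x,t)=x$ whenever $t\in\{0,1\}$ or $z=z_0$;*
- *the map $\alpha:S^d\to\Omega M$, $\alpha(z)=\beta(z,x_0,\cdot)$, satisfies $\alpha^*\xi\ne0$ for some $\xi\in H^d(\Omega M;\mathbb Q)$.*

*Proof.* The homotopy groups of $M$ are finitely generated. They are not all finite, because $M$ has a rational fundamental class. Let $q\geq2$ be the largest degree in which $\pi_q(M)$ is infinite.

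The manifold $M$ has the homotopy type of a finite complex with one vertex and no 1-cells. Restriction to successive skeleta builds the based mapping space $\operatorname{Map}_*(M,M)$ from finitely many fibrations. Their non-empty fibres are, up to homotopy, finite products of copies of $\Omega^jM$ with $j\ge2$. The groups $\pi_{q-1+j}(M)$ are finite, so $\pi_{q-1}(\operatorname{Map}_*(M,M),\mathrm{id})$ is finite.

Evaluation at $x_0$ gives the exact sequence
$$\pi_q(\operatorname{Map}(M,M),\mathrm{id})\to\pi_q(M)\to\pi_{q-1}(\operatorname{Map}_*(M,M),\mathrm{id}).$$
So some class in the first group maps to an element of infinite order. Put $d=q-1$, write $S^q$ as the reduced suspension of $S^d$, and take a smooth representative $\beta$ of this class. Then $\alpha$ has infinite order in $\pi_d(\Omega M)$, and (Q6) provides $\xi$. ∎

Rational ellipticity is used only in this lemma. Theorems D and B(1) therefore also hold for the product of such a manifold with any simply connected closed manifold.

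Define
$$A=1+\max_{z,x}\int_0^1|\partial_t\beta(z,x,t)|_g^2\,dt,\qquad L_*(g)=2A .$$
Suppose that $\gamma$ has length $L>2A$ and is not connectable. Assume (N). Fix an **odd** $m$ large enough for Lemma 3, and write
$$\ell=mL,\qquad e=e_m,\qquad O^\pm=O_m^\pm,\qquad Y=\{E_0<e\}.$$

For $c\in\Lambda_m$, let $I_z(c)$ be the loop that runs through $c$, linearly rescaled, on $[0,\ell-1]$, and then runs through $\beta(z,c(0),\cdot)$ on $[\ell-1,\ell]$. It depends continuously on $(z,c)$. Since $g_s\le2g$ and $\ell\ge2$, whenever $E_s(c)\le e$ we have
$$E_s(I_zc)\le\frac{\ell}{\ell-1}E_s(c)+(A-1)\le E_s(c)+A. \tag{1}$$
The map $I_{z_0}$ inserts a constant piece. Shrinking that piece gives a homotopy from $I_{z_0}$ to the identity, along which (1) continues to hold.

### Step 1: the local disc and its Thom class

Take disjoint open tubular neighbourhoods $U^\pm$ of $O^\pm$, and put $U=U^+\cup U^-$. By the Morse–Bott lemma we may assume that
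$$E_0=e+\|x_+\|^2-\|x_-\|^2\quad\text{on }U^+.$$
Here $x_-$ lies in the negative bundle $\mathcal N\to O^+$, which has finite rank $\nu$.

The monodromy of $\mathcal N$ is the time shift by $L$, whose $m$-th power is the identity. Since $m$ is odd, $\mathcal N$ is orientable. Pulling back its Thom class by $x_-$ and using excision, we obtain a class
$$\vartheta\in H^\nu(Y\cup U,\;Y\cup U^-;\mathbb Q).$$

Let $f_0:D\to U^+$ be the inclusion of a small closed $\nu$-disc centred at the origin of a fibre of $\mathcal N$. Then $f_0^*\vartheta\ne0$ in $H^\nu(D,\partial D;\mathbb Q)$.

The 2-jet of $V$ vanishes along $\gamma$, so $W=O(\|x_-\|^3)$ on this disc. If the disc is small enough, then for some $\eta\in(0,A)$,
$$E_1\circ f_0\le e\ \text{ on }D,\qquad E_1\circ f_0\le e-\eta\ \text{ on }\partial D .$$

### Step 2: lowering the boundary and inserting the sphere

Apply Lemma 4 with $(a,b)=(e-A,e-\eta)$. By Lemma 3, the set $O$ is empty. The flow deforms $f_0$ to a map $f$ with
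$$E_1\circ f\le e\ \text{ on }D,\qquad E_0\circ f<e-A\ \text{ on }\partial D .$$
Put $\Sigma=S^d\times D$ and $Q=\{E_1\le e+A\}$. By (1), the formula $F_0(z,u)=I_z(f(u))$ defines a map of pairs
$$F_0:(\Sigma,\partial\Sigma)\to(Q,Q\cap Y).$$
Its restriction $F_0(z_0,\cdot)$ is homotopic to $f_0$ as a map $(D,\partial D)\to(Q,Q\cap Y)$.

Now apply Lemma 4 with $(a,b)=(e,e+A)$. By Lemma 3, this time $O=O^+\cup O^-$. Let $\psi_t$ and $T$ be the resulting flow and time, and put
$$F=\psi_T\circ F_0:(\Sigma,\partial\Sigma)\to(Y\cup U,Y).$$
As maps into this pair,
$$F(z_0,\cdot)\simeq\psi_T\circ f_0\simeq f_0 .$$
The second homotopy is $\psi_t\circ f_0$. It fixes the centre of $D$ and keeps every other point in $Y$.

Hence $F^*\vartheta\neq0$ in $H^\nu(\Sigma,\partial\Sigma;\mathbb Q)$. Let $p:\Sigma\to S^d$ be the projection, and put $\sigma=p^*\alpha^*\xi$. The Künneth formula gives
$$\sigma\smile F^*\vartheta\ne0\quad\text{in }H^{d+\nu}(\Sigma,\partial\Sigma;\mathbb Q). \tag{2}$$

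### Step 3: the same product vanishes

The open sets
$$B=F^{-1}(U^+),\qquad B'=F^{-1}(Y\cup U^-)$$
cover $\Sigma$, and $\partial\Sigma\subset B'$. The class $F^*\vartheta$ comes from $H^\nu(\Sigma,B';\mathbb Q)$. We claim that $\sigma|_B=0$.

Since $M$ is simply connected, there is a contraction $\gamma_r$ of the $L$-periodic loop $\gamma$ to $x_0$. The loops $\gamma_r(\theta+\cdot)$ contract $O^+$ inside $\Lambda_m$. Hence $U^+$ is contractible in $\Lambda_m$, and $F|_B$ is null-homotopic.

On the other hand, $f$ is homotopic to the constant map whose value is the constant loop $x_0$. So $F$ is homotopic to $\alpha\circ p$ as a map into the free loop space.

There is therefore a homotopy of free loops $h_r(y)$, $y\in B$, from $\alpha(p(y))$ to the constant loop $x_0$. Let $w_r(y)$ be the path traced by the base point up to time $r$. The based loops
$$w_r(y)*h_r(y)*\overline{w_r(y)}$$
deform $\alpha(p(y))$ to $w_1(y)*\overline{w_1(y)}$, which contracts canonically. Thus $\alpha\circ p|_B$ is null-homotopic in $\Omega M$. This proves the claim.

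So $\sigma$ comes from $H^d(\Sigma,B;\mathbb Q)$, and the product in (2) comes from $H^{d+\nu}(\Sigma,B\cup B';\mathbb Q)=0$. This contradiction shows that $\gamma$ is connectable.

### The generic statement

Fix $T\in\mathbb N$. By (Q1), every non-empty open subset of $\mathcal G$ contains a non-empty open set on which all prime closed geodesics of length at most $T$ belong to finitely many continuous families.

Treat these families in turn. Suppose that, for some metric in the current open set, the member of the family is hyperbolic and longer than $L_*$. By what we have just proved, we can pass to a non-empty open subset on which it has a transverse homoclinic. If there is no such metric, keep the current open set.

It follows that, for an open dense set of metrics $g$, every prime hyperbolic closed geodesic with length in $(L_*(g),T]$ has a transverse homoclinic. Intersect these sets and the sets $\mathcal B_T$ over all $T$. A metric in the intersection has only finitely many closed geodesics of length at most $L_*(g)$. This proves Theorem D. ∎

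## 5. Proof of Theorem E

Let $\gamma$ have index zero and not be connectable. Assume (N). By (Q5), all the circles $O_k^\pm$ are non-degenerate local minima of every $E_s$.

Let $X$ be the universal cover of $M$, with distances measured by $g$. Let $\tilde\gamma$ be a lift of $\gamma$, and let $\tau$ be the deck transformation with $\tau\tilde\gamma(t)=\tilde\gamma(t+L)$.

### Step 1: $\tilde\gamma$ is minimizing

Suppose not. Then, for some $k$, the path $\gamma|_{[0,kL]}$ is smoothly homotopic, with fixed endpoints, to a path of $g$-energy less than $kL/2$. Multiplying $V$ by a small positive constant preserves (N). So we may assume that the $g_1$-energy of that path is also less than $kL/2$.

Apply this homotopy to the first $k$ turns of $\gamma\in\Lambda_m$. We obtain a path from $O_m^+$ to $\{E_0<e_m\}$ inside $\{E_1\le e_m+A\}$, where $A>0$ does not depend on $m$.

For large $m$, Lemmas 3 and 4 apply with $(a,b)=(e_m,e_m+A)$. The set $O$ consists of local minima, so it has an open neighbourhood $U$ disjoint from $\{E_0<e_m\}$. The deformed path lies in the union of these two disjoint open sets and meets both. This is a contradiction, and (1) follows.

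### Step 2: the gradient flow

By Step 1, $\tau$ has infinite order, and for every $x\in X$,
$$\operatorname{dist}(x,\tau^mx)\ \ge\ \lim_{j\to\infty}\frac1j\operatorname{dist}(x,\tau^{jm}x)=mL. \tag{3}$$
Let $\tilde\Lambda_m$ be the space of locally $H^1$ curves $c:\mathbb R\to X$ with $c(t+mL)=\tau^mc(t)$. It covers a component of $\Lambda_m$, and we lift the metric and the functionals to it.

By (3), each such curve has length at least $mL$ per period, for both $g$ and $g_1$. Hence, on $\tilde\Lambda_m$,
$$E_0\ge e_m,\qquad W\le E_1-e_m,\qquad \int_0^{mL}(|\dot c|_{g_1}-1)^2dt\le2(E_1-e_m). \tag{4}$$

Let $\tilde O$ be the set of shifts of $\tilde\gamma$, and let $\phi_r$ be the negative gradient flow of $E_1$. We claim:

> **(∗)** For each $A$ and all large $m$, every compact connected subset of $\tilde\Lambda_m\cap\{E_1\le e_m+A\}$ that contains $\tilde\gamma$ converges uniformly to $\tilde O$ under $\phi_r$.

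Indeed, by (4) and Lemma 3, the critical set in this sublevel consists of non-degenerate manifolds of local minima. By the Palais–Smale condition on $\Lambda_m$, every trajectory converges to one of them. Their basins are disjoint and relatively open, and each manifold attracts the compact subsets of its basin uniformly. One of these manifolds is $\tilde O$. This proves (∗).

### Step 3: there are no parallel lifts

*Claim.* Let $\eta$ be a lift of a shift of $\gamma^\pm$. If $\tau^k\eta=\eta(\kappa+\cdot)$ for some $k\ge1$ and $\kappa>0$, then $\eta\in\tilde O$.

The curve $\eta$ is minimizing, so the limit in (3) gives $\kappa=kL$. Since $X$ is simply connected, there is a smooth map $\Phi:\mathbb R\times[0,1]\to X$ with
$$\Phi(\cdot,0)=\tilde\gamma,\qquad\Phi(\cdot,1)=\eta,\qquad\Phi(t+kL,u)=\tau^k\Phi(t,u).$$
For $m$ a multiple of $k$ and $0\le r\le mL/2+1$, put
$$u_r(t)=\min\{1,\max\{0,\,r-\operatorname{dist}(t,mL\mathbb Z)\}\},\qquad c_r(t)=\Phi(t,u_r(t)).$$
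This is a path in $\tilde\Lambda_m$ from $\tilde\gamma$ to $\eta$.

The set $\{0<u_r<1\}$ has measure at most $2$ per period, and the speed of $c_r$ is uniformly bounded there. Elsewhere $c_r$ follows $\tilde\gamma$ or $\eta$ at unit speed. So $E_1(c_r)\le e_m+A$, with $A$ independent of $m$. Since $\eta$ is a critical point, (∗) gives $\eta\in\tilde O$. This proves the claim.

If a deck transformation $h$ commutes with $\tau^k$, apply the claim to $h\tilde\gamma$. We get $h\tilde\gamma=\tilde\gamma(\theta+\cdot)$ for some $\theta$. Projecting to $M$ shows that $\theta\in L\mathbb Z$, so $h\in\langle\tau\rangle$. This proves (2).

### Step 4: a gradient bound independent of $m$

The line $\tilde\gamma(\mathbb R)$ is properly embedded, and $\langle\tau\rangle$ acts cocompactly on it. Fix a closed tubular neighbourhood $P$ of this line, of small constant radius.

*Claim.* For each $A$ there is $\delta>0$ such that, for all large $m$, every $c\in\tilde\Lambda_m$ with $E_1(c)\le e_m+A$ and $\|dE_1(c)\|<\delta$ lies in $P$.

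Otherwise there are counterexamples $c_j\in\tilde\Lambda_{m_j}$ with $m_j\to\infty$ and $\|dE_1(c_j)\|\to0$. By (4), Lemma 2 applies to their projections. Pass to its subsequence and fix its sign. For every $t$, the curve $c_j(t+\cdot)$ is then $o(1)$-close on $[-1,1]$ to a lift $\eta_t$ of a shift of $\gamma^\pm$, uniformly in $t$.

The orbit $\Gamma^\pm$ is an embedded circle in $TM$. So two such lifts that are sufficiently close on an interval of length $1$ differ by a small shift. For large $j$ we can therefore write $\eta_t=\eta(\theta_t+\cdot)$ for a single lift $\eta$, with
$$\theta_{t'}-\theta_t=t'-t+o(1)\qquad\text{for }|t'-t|\le1 .$$
Comparing $\eta_{m_jL}$ with $\tau^{m_j}\eta_0$ gives $\tau^{m_j}\eta=\eta(\kappa+\cdot)$ for some $\kappa>0$. By Step 3, $\eta\in\tilde O$. Hence $c_j$ lies in $P$ for large $j$, which is a contradiction.

### Step 5: $M$ is aspherical

Suppose not. Let $q\ge2$ be the least degree with $\pi_q(X)\ne0$. By the Hurewicz theorem, there are a point $z_0\in S^{q-1}$ and a smooth map $\beta:S^{q-1}\times[0,L]\to X$ with
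$$\beta(z,0)=\tilde\gamma(0),\qquad\beta(z,L)=\tilde\gamma(L),\qquad\beta(z_0,\cdot)=\tilde\gamma|_{[0,L]},$$
such that the induced map $S^q\to X$ is non-zero in $H_q(X;\mathbb Z)$.

Let $F_m(z)\in\tilde\Lambda_m$ be the curve that equals $\beta(z,\cdot)$ on $[0,L]$ and $\tilde\gamma$ on $[L,mL]$. These curves satisfy $E_1\le e_m+A$ and lie within distance $R_0$ of $P$, where $A$ and $R_0$ do not depend on $m$. For large $m$, (∗) shows that the gradient flow carries the whole family $F_m$ into $P$ in finite time.

We show that this deformation stays within a distance of $P$ that does not depend on $m$. Put $c^r=\phi_r(F_m(z))$ and $v(r)=\|dE_1(c^r)\|$. By (4),
$$\int_0^\infty v(r)^2\,dr\le A .$$
Given $r$, let $r'\le r$ be the last time at which the curve lies in $P$, or let $r'=0$ if there is no such time. By Step 4, $v\ge\delta$ on $(r',r)$, so $\int_{r'}^rv\le A/\delta$. Since $\sup|\zeta|\le2\|\zeta\|$, the curve $c^r$ lies within distance
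$$R=R_0+2A/\delta$$
of $P$.

Lift a triangulation of $M$ to $X$. Choose a $\tau$-invariant subcomplex $N$ that contains the closed $R$-neighbourhood of $P$ and has compact quotient $N/\langle\tau\rangle$. Then $H=H_q(N;\mathbb Z)$ is a finitely generated module over the Noetherian ring $\mathsf R=\mathbb Z[\tau^{\pm1}]$. The sphere $\beta$ defines a class $b\in H$, which is non-zero because its image in $H_q(X;\mathbb Z)$ is non-zero.

The family $F_m$ defines a map
$$S^{q-1}\times(\mathbb R/mL\mathbb Z)\to N/\langle\tau^m\rangle .$$
This map factors through the sphere $\beta$ with an arc attached, so it sends the fundamental class to the image of $b$. We have just deformed it, inside $N/\langle\tau^m\rangle$, into $P/\langle\tau^m\rangle\simeq S^1$. Since $q\geq2$, the image of $b$ is zero. The Wang exact sequence
$$H\xrightarrow{\,1-\tau^m\,}H\longrightarrow H_q(N/\langle\tau^m\rangle;\mathbb Z)$$
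therefore gives
$$b\in(1-\tau^m)H\qquad\text{for all large }m. \tag{5}$$

Choose a maximal ideal $\mathfrak m\subset\mathsf R$ containing the annihilator of $b$. By Krull's intersection theorem, every element of $\bigcap_i\mathfrak m^iH$ is annihilated by an element of $1+\mathfrak m$. Hence $b\notin\mathfrak m^iH$ for some $i$.

The field $\mathsf R/\mathfrak m$ is finitely generated as a ring, so it is finite. Thus $\mathsf R/\mathfrak m^i$ is finite, and $1-\tau^m\in\mathfrak m^i$ for arbitrarily large $m$. This contradicts (5), and proves Theorem E. ∎

## 6. Proofs of the generic results

**Proof of Theorem B.** Let $g$ belong to every $\mathcal B_T$ and to the residual set of (Q2). If $M$ is simply connected, let it also belong to the residual set of (Q3). Such metrics are dense, so it suffices to show that $g\in\overline{\mathcal H}$. By (Q2), we may assume that all closed geodesics of $g$ are hyperbolic.

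In case (1), $g$ has infinitely many prime closed geodesics, and only finitely many below any given length. So one of them is longer than $L_*(g)$, and Theorem D applies.

In cases (2) and (3), take a non-trivial $h\in\pi_1(M)$. In case (3), take it so that its centralizer is not infinite cyclic. A shortest loop in the free homotopy class of $h$ is an iterate $\gamma^k$ of a prime closed geodesic, and it has index zero. By (Q5), $\gamma$ has index zero. In case (2), conclusion (3) of Theorem E fails. In case (3), conclusion (2) fails. In both cases $\gamma$ is connectable, so $g\in\overline{\mathcal H}$. ∎

**Proof of Theorem A.** If $M$ is simply connected, use Theorem B(1) or (Q4). If $M$ is neither simply connected nor aspherical, use Theorem B(2). If $\pi_1(M)$ has exponential growth, use (Q4).

It remains to treat aspherical $M$ whose fundamental group has polynomial growth. By (Q7), the infinite group $\pi_1(M)$ has a nilpotent subgroup of finite index. Let $h\ne1$ be central in that subgroup. Its centralizer in $\pi_1(M)$ has finite index. If this centralizer were infinite cyclic, a finite cover of $M$ would be homotopy equivalent to a circle. That is impossible for a closed manifold of dimension at least two. So Theorem B(3) applies. ∎

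**Proof of Corollary C.** Use (Q3) if $M$ is simply connected, and Theorem B(2) otherwise. ∎
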